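# A PTAS for Survivable Network Design in Doubling Metrics and Planar Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the survivable network design problem, each pair of terminals asks for a number of edge-disjoint paths. The goal is to buy a cheapest multiset of edges that provides them. We give a deterministic polynomial-time approximation scheme (PTAS) for arbitrary pairwise requirements bounded by any constant. It applies to doubling metrics, Euclidean spaces of fixed dimension, graphs of bounded treewidth and planar graphs. Earlier schemes needed all requirements to be at most one, or to be determined by vertex labels.

For doubling metrics we follow the approach of Chan, Jiang and Jiang to prize collecting problems, in which a dense ball is replaced by one representative terminal. The new obstacle is that different classes of highly connected terminals can share their paths. We prove that these classes can nevertheless be spanned separately at a total cost proportional to the weight of the network.

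## 1 Introduction

We study the survivable network design problem (SNDP), also called the Steiner network problem. The input is a graph or metric space, a set $T$ of *terminals*, and an integer *requirement* $r(u,v)\ge0$ for each pair of terminals. A solution is a multiset of edges with $r(u,v)$ edge-disjoint paths between $u$ and $v$ for every pair. An edge may be bought several times, and each copy is paid for.

We write $R$ for the largest requirement. The case $R=1$ is the Steiner forest problem. Requirements are *vertex-based* if $r(u,v)=\min\{r_u,r_v\}$ for some labels $r_u$.

**Survivable Networks in General Metrics.** Steiner forest has a classical 2-approximation [GW95], which was recently improved slightly [AGH+25]. Jain [Jai01] obtained ratio 2 for arbitrary requirements. The problem contains Steiner tree, so it is APX-hard.

**Survivable Networks in Euclidean Spaces.** Building on Arora's scheme [Aro98], Czumaj, Lingas and Zhao [CLZ02] gave a PTAS for bounded vertex-based requirements. Borradaile, Klein and Mathieu [BKM15] gave one for Steiner forest in the plane.

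**Survivable Networks in Special Graphs.** In planar graphs, schemes are known for vertex-based requirements up to one [BKM09], two [BK08] and three [BZ17]. Bateni, Hajiaghayi and Marx [BHM11] gave a PTAS for Steiner forest in planar and bounded treewidth graphs. They also showed that it is NP-hard at treewidth 3.

**Beyond Euclidean Spaces.** A metric has *doubling dimension* at most $k$ if each ball is covered by $2^k$ balls of half its radius. Bartal, Gottlieb and Krauthgamer [BGK16] obtained a PTAS for TSP in such metrics by splitting the input into sparse instances. Schemes followed for Steiner forest [CHJ16, BG21] and for prize collecting TSP and Steiner tree [CJJ17].

**Our Contributions.** To our knowledge, no PTAS was known in any of these settings for pairwise requirements, even with $R=2$. For planar graphs, none was known for vertex-based requirements with $R\ge4$. We settle these cases.

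**Theorem 1.1.** *Fix $R$ and $\epsilon>0$. SNDP with arbitrary pairwise requirements at most $R$ has a deterministic polynomial-time $(1+\epsilon)$-approximation in:*

- *(a) finite metrics of fixed doubling dimension;*
- *(b) Euclidean spaces of fixed dimension, with Steiner points allowed anywhere;*
- *(c) graphs of fixed treewidth;*
- *(d) planar graphs.*

The degree of the polynomial depends on $R$, $\epsilon$ and the dimension or treewidth. We do not obtain a PTAS when $R$ is part of the input.

**Technical Issues.** A dynamic program must remember how the terminals inside a cluster are connected to their partners outside. For Steiner forest, this information is compressed by merging nearby trees and charging each merge to one of the trees. The charging works because the trees are disjoint. At higher connectivity, the analogue of a tree is a class of mutually $i$-edge-connected terminals.

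**Example Instance.** Take a cycle through $a_1,b_1,\dots,a_m,b_m$, double each edge $a_jb_j$, and set $r(a_j,b_j)=3$. The $m$ pairs form $m$ different 3-edge-connected classes, yet each pair uses the whole cycle for its third path. So a class does not own the edges that connect it. The example also shows that a solution may serve a small ball with edges far away from it.

**Our Insight: Representatives and Class Weights.** The scheme has three ingredients.

1. **A representative for each dense ball.** We take two ideas from Chan, Jiang and Jiang [CJJ17]. A local estimator only has to bound the weight of the global solution in a ball, even if that solution behaves differently from a local one. A dense ball can then be replaced by one terminal that summarizes it. Their representative carries a penalty that depends on the local solution. Ours carries the requirements that leave the ball.

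2. **Classes can be paid for separately.** Theorem 5.3 shows that the Steiner tree costs of all $i$-edge-connected classes sum to at most $i$ times the weight of the network. This lets us extend the grouping technique of [BHM11] to higher connectivity.

3. **Projection inside planar bricks.** We project the part of a solution near the boundary of a brick onto that boundary. This preserves every level of connectivity and needs no decomposition of the solution into trees.

**Paper Organization.** Section 2 gives notation and an outline. Section 3 analyzes the estimator, and Section 4 decomposes an instance into sparse ones. Section 5 proves the structural results used by the dynamic program of Section 6. Section 7 treats Euclidean spaces and planar graphs.

## 2 Preliminaries

We work in a connected graph $G$ with nonnegative lengths and shortest-path metric $d$. A finite metric is a complete graph. An instance is $W=(T,r)$ with $r\le R$, and $\mathrm{OPT}(W)$ is its optimal weight.

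Let $\mathrm{mst}(S)$ and $\mathrm{smt}(S)$ be the weights of a minimum spanning tree and a minimum Steiner tree of $S$. We use $\mathrm{smt}\le\mathrm{mst}\le2\,\mathrm{smt}$ and $\mathrm{OPT}(W)\le R\,\mathrm{smt}(T)$.

**Fact 2.1 (Packing).** *In doubling dimension $k$, a set of diameter $D$ with pairwise distances above $\rho$ has $O(1+D/\rho)^k$ points. Hence, for $0<a<1$, any $m$ points in a ball of radius $2h$ have a Steiner tree of weight at most $(am+c_a)h$, where $c_a$ depends only on $a$ and $k$.*

For the second statement, join the points to an $ah$-net of the ball and span the net.

**Networks.** A *network* is a multigraph whose vertices are placed at points of the metric, possibly several at one point. The weight $w$ of an edge is the distance between its ends. Identifying vertices never lowers connectivity, so a feasible network gives a solution of no greater weight. Optimal solutions are always taken with multiplicities at most $R$.

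Let $\partial(Y)$ be the number of edges leaving a vertex set $Y$. Two vertices are *$i$-connected* if every cut separating them has at least $i$ edges. This is an equivalence relation, and its classes on $T$ are the *$i$-classes*.

A *hub* consists of $R$ copies of a connected graph. No cut with fewer than $R$ edges splits a hub, so a hub acts as a single vertex for feasibility.

**Profiles.** The *profile* of a network on a set $Z$ of vertices, called *ports*, is
$$p(S)=\min\big\{R,\ \min\{\partial(Y):Y\cap Z=S\}\big\}\qquad(S\subseteq Z).$$
It determines which ports are $i$-connected for $i\le R$. The profile on a subset of $Z$, its *restriction*, is obtained by minimization.

If edge-disjoint networks share only ports, the profile of their union is the sum of their profiles, truncated at $R$. So a part of a network that contains no terminals other than ports can be replaced by one with the same or a larger profile.

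**Simplifying the Instance.** We use prize-collecting clustering.

**Proposition 2.2** ([BHM11]). *Given a graph with vertex potentials $\phi\ge0$, one can find in polynomial time a subgraph $Z$ of weight at most $2\sum_v\phi_v$ with the following property. For every subgraph $H$ there is a vertex set $Q$ with $\sum_{v\in Q}\phi_v\le w(H)$, such that any two vertices outside $Q$ that are connected in $H$ are connected in $Z$.*

**Lemma 2.3.** *In polynomial time, the requirements of $W$ can be partitioned into instances $W_j=(T_j,r_j)$ with*
$$\sum_j\mathrm{OPT}(W_j)\le(1+\epsilon)\mathrm{OPT}(W),\qquad\sum_j\mathrm{smt}(T_j)\le(2+4R/\epsilon)\,\mathrm{OPT}(W).$$

*Proof.* Let $A$ be a 2-approximate Steiner forest for the pairs with positive requirement, so $w(A)\le2\,\mathrm{OPT}(W)$. Contract each tree of $A$ and give it potential $R/\epsilon$ times its weight. Other vertices get potential zero. The components of $A\cup Z$ define the instances, which gives the second bound.

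Apply Proposition 2.2 with $H$ the support of an optimal solution $F$. Serve the trees in $Q$ by hubs, at total cost at most $\epsilon w(F)$. Each component of $F$ contains remaining terminals from at most one instance, and we give it to that instance. ∎

It therefore suffices, for each fixed $0<\gamma\le1/4$, to find a solution of weight at most
$$\mathrm{OPT}(W)+O(\gamma R)\,\mathrm{smt}(T).\tag{1}$$

### 2.1 Overview

Let $(X,d)$ have doubling dimension $k$. The letter $C$ denotes constants that depend only on $k$, $R$ and $\gamma$.

**Net Graph.** We use a standard hierarchical spanner (see [GGN06]). Let $\Lambda\ge32$ satisfy $16/(\Lambda-4)\le\gamma$. Let $h_0$ be a power of two below a quarter of the smallest distance. A *height* is a power of two $h\ge h_0$.

Put $N_{h_0}=X$. Let $N_h$ be an $(h/\Lambda)$-net of $N_{h/2}$, and stop when one point remains. The graph $\Gamma$ has a *node* $(u,h)$, located at $u$, for each $u\in N_h$. Its edges are as follows.

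- $(u,h)$ is joined to $(v,h)$ if $d(u,v)\le h$.
- $(u,h)$ is joined to $(v,2h)$, where $v$ is the point of $N_{2h}$ closest to $u$.

Lengths are the distances between locations. Terminals are placed at height $h_0$.

The graph has polynomial size and degree at most $C$. No edge is longer than the larger height of its ends. Distances grow by a factor of at most $1+\gamma$: to go from $u$ to $v$, climb to the first height $h\ge d(u,v)+4h/\Lambda$, cross, and descend.

We solve the problem in $\Gamma$. Until the end of Section 5.1, OPT and smt refer to $\Gamma$, while balls and mst refer to $X$.

**Sparse Instances.** A set $T$ is *$q$-sparse* if $\mathrm{mst}(T\cap B(x,h))\le qh$ for all $x\in X$ and all heights $h$. Lemma 5.2 and Theorem 6.1 give a $(1+\gamma)$-approximation DP for sparse instances, for every constant sparsity. The threshold $q$ below is a constant chosen in Section 4.

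> **Algorithm ALG$(W)$.**
> 1. **Sparse instance.** If $T$ is $q$-sparse, return DP$(W)$.
> 2. **Critical ball.** Take the least height $h$ for which some $x$ has $\mathrm{mst}(T\cap B(x,h))>qh$.
> 3. **Decomposition.** Split $W$ into a $Cq$-sparse instance $W_1$ and an instance $W_2$ with fewer terminals.
> 4. **Recursion.** Return the union of DP$(W_1)$ and ALG$(W_2)$.

**Analysis of Approximation Ratio.** Section 4 proves that the union is feasible and that
$$\mathrm{OPT}(W_1)+\mathrm{OPT}(W_2)\le\mathrm{OPT}(W)+\gamma qh,\tag{2}$$
$$\mathrm{smt}(T_2)\le\mathrm{smt}(T)-qh/4.\tag{3}$$
By (3), the values $qh$ sum to at most $4\,\mathrm{smt}(T)$ over the recursion. By (2), the output weighs at most $(1+\gamma)(\mathrm{OPT}(W)+4\gamma\,\mathrm{smt}(T))$. This gives (1), and hence Theorem 1.1(a).

**Analysis of Running Time.** There are at most $|T|$ calls to DP, and the other steps take polynomial time.

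## 3 Sparsity Estimator for SNDP

The estimator is the spanning tree weight of the terminals in a ball. It ignores the requirements, so it can be far above the local optimum. We only need it as an upper bound.

Let $U_h(x,\rho)$ be the set of nodes of height at most $h$ located in $B(x,\rho)$. Let $\mu_F(x,h)$ be the weight of the edges of $F$ with both ends in $U_h(x,3h)$.

**Lemma 3.1 (Small Cuts).** *Let $F$ have multiplicities at most $R$, and let $I\subseteq[h,2h]$ be an interval. For some $\rho\in I$, at most $\mu_F(x,h)/|I|+C$ edges of $F$ leave $U_h(x,\rho)$.*

*Proof.* By packing, at most $C$ leaving edges go from height $h$ to height $2h$. Any other leaving edge has length at most $h$, so it is counted in $\mu_F(x,h)$. It is cut for a set of radii whose measure is at most its length. Average over $I$. ∎

**Lemma 3.2 (Local Sparsity Estimator).** *Let $q\ge1$, and suppose $\mathrm{mst}(T\cap B(y,2h))\le qh$ for all $y$. Then every optimal solution $F$ of every instance on $T$ has $\mu_F(x,h)\le Cqh$ for all $x$.*

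*Proof.* Let $m=\max_x\mu_F(x,h)/h$. For any $y$, choose $\rho\in[h,2h]$ such that at most $m+C$ edges leave $U=U_h(y,\rho)$.

Replace the edges inside $U$ by a hub spanning the terminals in $U$ and the inner ends of the leaving edges. This amounts to contracting $U$, so the result is feasible. By optimality and Fact 2.1, for every $0<a<1$,
$$w(F[U_h(y,h)])\le w(F[U])\le2R\big(q+a(m+C)+c_a\big)h.$$

Cover $B(x,3h)$ by $c_0$ balls $B(y,h/2)$, where $c_0$ depends only on $k$. An edge counted in $\mu_F(x,h)$ of length at most $h/2$ lies in one of the sets $U_h(y,h)$. A longer edge has an end of height $h$, so there are at most $C$ of those. Therefore
$$m\le2Rc_0\big(q+a(m+C)+c_a\big)+C.$$
Taking $a=1/(4Rc_0)$ gives $m\le Cq$. ∎

## 4 Decomposition into Sparse Instances

Let $B(x,h)$ be the critical ball. Then $h>h_0$, because a ball of radius $h_0$ contains one point. Every ball of radius $2h$ is covered by $C$ balls of radius $h/2$, none of which is critical. Hence
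$$\mathrm{mst}(T\cap B(y,2h))\le Cqh\quad\text{for all }y.\tag{4}$$

Divide $B(x,2h)\setminus B(x,h)$ into $J$ annuli of width $h/J$. The integer $J$ is chosen later. The constants $C$ depend on neither $J$ nor $q$, and $C_J$ denotes constants that may also depend on $J$.

**Claim 4.1 (Choosing the Annulus).** *Some annulus $A$ has $\mathrm{mst}(T\cap A)\le(Cq/J+C_J)h$.*

*Proof.* By (4), the terminals in $B(x,2h)$ lie on a path of length at most $Cqh$. Break it into at most $CqJ$ subpaths of length at most $h/J$ that cover these terminals. Each subpath has terminals in at most two annuli, so some annulus meets at most $Cq$ of them. Join those subpaths using Fact 2.1 with $a=1/J$, and convert the Steiner tree to a spanning tree. ∎

**Cutting Ball and Sub-Instances.** Choose the annulus $A$ that minimizes $\mathrm{mst}(T\cap A)$, and let $B$ be the ball bounded by its outer radius. Choose a *representative* $c\in T\cap B(x,h)$, and put
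$$T_1=T\cap B,\qquad T_2=(T\setminus B)\cup\{c\}.$$
In $W_1=(T_1,r_1)$ and $W_2=(T_2,r_2)$, pairs not involving $c$ keep their requirements. For the remaining pairs,
$$r_1(u,c)=\max_{v\in T_2}r(u,v),\qquad r_2(v,c)=\max_{u\in T_1}r(u,v).$$

**Lemma 4.2 (Combining Solutions).** *The union of solutions to $W_1$ and $W_2$ solves $W$. Moreover, $|T_2|<|T|$ and $T_1$ is $Cq$-sparse.*

*Proof.* A pair with one terminal on each side has the required connectivity to $c$ from both ends, so transitivity applies. The critical ball contains at least two terminals, so $|T_2|<|T|$.

Passing to a subset at most doubles mst. So $T_1$ is sparse at heights below $h$ by the minimality of $h$, and at the other heights by (4). ∎

**Lemma 4.3 (Combining Costs).** *For suitable constants $J$ and $q$, inequalities (2) and (3) hold.*

*Proof.* Let $F$ be optimal for $W$. By (4) and Lemmas 3.1 and 3.2, there is a radius $\rho$ between the two radii of $A$ such that at most $CqJ$ edges leave $U=U_h(x,\rho)$.

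Let $Y$ consist of $c$, the terminals in $A$, and the inner ends of these edges. Claim 4.1 and Fact 2.1 with $a=1/J^2$ give a hub $H$ on $Y$, with new interior vertices, of weight at most $(Cq/J+C_J)h$. Define
$$F_1=F[U]\cup H,\qquad F_2=(F\setminus F[U])\cup H.$$

After contracting $H$, the network $F_1$ is $F$ with $Y$ and all nodes outside $U$ identified. This identifies all of $T_2$ with $c$, so $F_1$ solves $W_1$. Likewise, $F_2$ becomes $F$ with $Y\cup U$ identified. This identifies all of $T_1$ with $c$, so $F_2$ solves $W_2$.

The total weight is $w(F)+2w(H)$. Choose $J$, and then $q$, so that $2w(H)\le\gamma qh$. This proves (2).

The argument applies to every instance on $T$. For the instance with all requirements equal to one, it gives
$$\mathrm{smt}(T_1)+\mathrm{smt}(T_2)\le\mathrm{smt}(T)+\gamma qh.$$
Criticality gives $\mathrm{smt}(T_1)>qh/2$, and (3) follows from $\gamma\le1/4$. ∎

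## 5 Structure of Sparse Instances and Connectivity Classes

### 5.1 Carvings of Sparse Instances

A *carving* of a set repeatedly splits it into two nonempty parts until only singletons remain. All sets that arise are its *clusters*.

**Definition 5.1.** Let $\mathcal K$ be a family of subsets of $T$. We call $T$ *$(b,\mathcal K)$-thin* if the following holds for any optimal solutions $F_0,F_1$ of any two instances on $T$. The vertices of the graph have a carving in which every cluster $U$ is left by at most $b$ distinct edges of $F_0\cup F_1$ and satisfies $U\cap T\in\mathcal K$.

The carving may depend on the solutions. The algorithm only needs to know $\mathcal K$.

**Lemma 5.2.** *If $T$ is $q$-sparse for a constant $q\ge1$, then it is $(b,\mathcal K)$-thin in $\Gamma$ for a constant $b$ and a family $\mathcal K$ computable in polynomial time.*

*Proof.* **Part I: The family.** We build an auxiliary connected graph $G_0$. Construct nets $N'_h$ of $T$ as in Section 2.1, with new nodes $(t,h)$. Identify the nodes of height $h_0$ with the terminals, and join consecutive copies of each point.

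For each edge $uv$ of a minimum spanning tree of $T$, of length $\ell$, choose $h$ with $4h/\Lambda<\ell\le8h/\Lambda$. Take $u',v'\in N'_h$ within $2h/\Lambda<\ell/2$ of $u,v$, and join $(u',h)$ to $(v',h)$. This edge has length less than $2\ell\le h$.

The spanning tree joins $u$ to $u'$, and $v$ to $v'$, by edges shorter than $\ell$. So $G_0$ is connected, by induction on $\ell$. Its degree is at most $C$ by packing.

An edge of $G_0$ of positive length inside $U_h(x,3h)$ comes from a spanning tree edge inside $B(x,4h)$. Those tree edges weigh at most $\mathrm{mst}(T\cap B(x,4h))$ in total. Hence $\mu_{G_0}(x,h)\le8qh$.

Let $\mathcal K$ consist of the sets $U\cap T$ for which at most $b$ edges of $G_0$ leave $U$. As $G_0$ is connected, the leaving edges determine $U\cap T$ up to complement. So $\mathcal K$ can be listed in polynomial time.

**Part II: The carving.** Let $H$ be the simple graph underlying $F_0\cup F_1\cup G_0$, and let $\Delta\le C$ be its degree. By Lemma 3.2 and the proof of Lemma 3.1, there is a constant $c_1$ with the following property. For all $x$ and $h$, some $\rho\in[h,2h]$ has at most $c_1$ edges of $H$ leaving $U_h(x,\rho)$.

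Start with the set of all nodes. Suppose a cluster $U$ with at least two nodes is left by $m\le b$ edges. If $m\le b-\Delta$, split off any node.

Otherwise, give each node of $U$ a mass equal to its number of leaving edges. Let $c_2$ be the number of balls of radius $h/2$ needed to cover any ball of radius $2h$. Take the least $h$ for which some $U_h(x,h)$ has mass at least $m/(4c_2)$. For large $b$ we have $h>h_0$, since $U_{h_0}(x,h_0)$ is a single node.

The set $U_h(x,2h)$ is covered by $c_2$ sets $U_{h/2}(y,h/2)$ and at most $C$ nodes of height $h$. Its mass is therefore at most $m/4+C\Delta\le m/2$. Split $U$ by the set $U_h(x,\rho)$ with at most $c_1$ leaving edges. Both parts are nonempty, and each is left by at most $(1-\frac1{4c_2})m+c_1\le b$ edges if $b$ is a large enough constant.

Finally, delete the auxiliary nodes from the carving. ∎

### 5.2 Weights of Connectivity Classes

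The results of this subsection hold in every metric.

**Theorem 5.3 (Class Weights).** *Let $A_1,\dots,A_p$ be nonempty vertex sets of a network $F$. Suppose two of their vertices are $i$-connected exactly when they belong to the same set. Then*
$$\sum_j\mathrm{smt}(A_j)\le i\cdot w(F).$$

*Proof.* We use induction on $p$. The case $p\le1$ is immediate.

For $p\ge2$, take a Gomory–Hu tree of $F$ [GH61]. Each tree edge defines a minimum cut between its ends, and the connectivity of two vertices is the least cut value on their tree path. Removing the tree edges of value below $i$ puts the sets $A_j$ in distinct components.

Root the tree in the component of $A_1$. Choose $j\ne1$ such that no other set lies below the component of $A_j$. Let $Y_0$ be the full subtree rooted at the top of that component. Then $\partial(Y_0)<i$, and $Y_0$ meets only $A_j$. Any two of the other sets are separated by a tree cut of value below $i$ that does not split $Y_0$.

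Fix $y\in A_j$. Let $Y\subseteq Y_0$ be inclusion-minimal with $y\in Y$ and $\partial(Y)<i$. Then $A_j\subseteq Y$.

For a nonempty $Z\subseteq Y\setminus\{y\}$, let $m(Z)$ count the edges from $Z$ to the outside of $Y$. Let $e(Z)$ count the edges from $Z$ to $Y\setminus Z$. Minimality gives
$$\partial(Y)-m(Z)+e(Z)=\partial(Y\setminus Z)\ge i>\partial(Y).$$
Thus $e(Z)\ge m(Z)+1$. In particular $F[Y]$ is connected, so $\mathrm{smt}(A_j)\le w(F[Y])$.

Since $m(Z)+1\le i$, we also get $(1-1/i)\,e(Z)\ge m(Z)$. By the max-flow min-cut theorem, the inner ends of the edges leaving $Y$ can each send one unit of flow to $y$ within $F[Y]$, with at most $1-1/i$ units on any edge. Hence their distances to $y$ sum to at most $(1-1/i)\,w(F[Y])$.

Contract $Y$ to one vertex placed at $y$. The weight drops by at least $w(F[Y])/i\ge\mathrm{smt}(A_j)/i$. The other sets stay $i$-connected, and their separating cuts survive. Apply the induction hypothesis. ∎

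A set *splits* a class if it contains some, but not all, of its terminals.

**Corollary 5.4.** *A vertex set left by $m$ edges splits at most $im$ of the $i$-classes.*

*Proof.* Apply Theorem 5.3 in the two-point metric that puts the two sides of the cut at distance one. ∎

**Lemma 5.5 (Merging Nearby Classes).** *Let $F_0$ be optimal for $W$, and let $\delta>0$. There is an instance $W'=(T,r')$ with $r\le r'\le R$ and $\mathrm{OPT}(W')\le(1+\delta R^3)\mathrm{OPT}(W)$ that has the following property. If $i\le R$, and $i$-classes $A,A'$ of $F_0$, possibly equal, satisfy*
$$d(A,A')\le\delta\min\{\mathrm{smt}(A),\mathrm{smt}(A')\},\tag{5}$$
*then $A\cup A'$ is $i$-connected in every solution of $W'$.*

*Proof.* For each $i$, form the graph on the $i$-classes whose edges are the pairs satisfying (5). In $W'$, require $i$-connectivity within each component of this graph.

Take a rooted spanning forest of the graph. For each forest edge, add to $F_0$ $i$ copies of a shortest path between the two classes, and charge them to the child class. By Theorem 5.3, level $i$ costs at most $\delta i^2w(F_0)$. Summing over $i$ gives the bound. ∎

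## 6 A PTAS for Thin Instances: Dynamic Program

**Theorem 6.1.** *Fix $b$, $R$ and $\gamma$. If $T$ is $(b,\mathcal K)$-thin, a $(1+\gamma)$-approximate solution can be found in time polynomial in the input size and $|\mathcal K|$.*

Put $\delta=\gamma/R^3$. A terminal $u\in K$ is *$i$-active* in $K$ if $r(u,v)=i$ for some $v\notin K$. As in [BHM11], we describe groups of active terminals by ordered lists of balls.

**Entries of DP.** An entry consists of the following.

- A set $K\in\mathcal K$.
- A set $Z$ of at most $b+R^3b$ ports, each with a location.
- Two functions $p,o:2^Z\to\{0,\dots,R\}$, meant to be the profiles of the inside and the outside of a cluster.
- For each $1\le i\le R$, a list of at most $R^2b(2/\delta+1)$ balls centered at terminals. Each ball is labeled by a port, and the balls cover the $i$-active terminals of $K$.

The *$i$-label* of an $i$-active terminal is the label of the first ball in list $i$ that contains it. Balls are regarded as subsets of $T$, so there are at most $|T|^2$ of them. The number of entries is polynomial.

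**Base Entries.** These have one port, $p=0$ and cost zero. Either $K=\emptyset$ and the port is a Steiner vertex, or $K=\{u\}$ and the port is $u$. The function $o$ and the lists are arbitrary.

**Consistency Checking.** Take two entries with disjoint sets $K_1,K_2$ and disjoint ports $Z_1,Z_2$. Take a multiset $E$ of at most $Rb$ edges between $Z_1$ and $Z_2$, with profile $a$. Extend all functions to $Z_1\cup Z_2$ by ignoring the ports they do not involve, and truncate sums at $R$.

These yield an entry with $K=K_1\cup K_2$ and $Z\subseteq Z_1\cup Z_2$, at additional cost $w(E)$, if the following conditions hold. Here $g=o+p_1+p_2+a$.

1. $p$ is the restriction of $p_1+p_2+a$ to $Z$.
2. $o_1$ is the restriction of $o+p_2+a$ to $Z_1$, and symmetrically for $o_2$.
3. For each $i$-active terminal of $K$, its old and new $i$-labels are $i$-connected according to $g$.
4. If $u\in K_1$, $v\in K_2$ and $r(u,v)=i\ge1$, their $i$-labels are $i$-connected according to $g$.

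**Final Solution.** We find a cheapest derivation tree for the entry with $K=T$, $Z=\emptyset$ and $p=o=0$. Costs are nonnegative, so no entry needs to repeat along a root-to-leaf path. A polynomial number of relaxation rounds therefore finds it.

**Lemma 6.2 (Feasibility).** *Every derivation of the final entry gives a feasible network.*

*Proof.* By condition 1 and upward induction, each $p$ is the profile of the network built below its entry. By condition 2 and downward induction, each $o$ is the profile of the remaining edges. So $g$ is always the profile of the whole network on $Z_1\cup Z_2$.

Suppose $r(u,v)=i\ge1$. At its base entry, $u$ is its own label. By condition 3, it remains $i$-connected to its $i$-label until the step that combines it with $v$. The same holds for $v$, and condition 4 connects the two labels. ∎

**Lemma 6.3 (Cost).** *Some derivation has cost at most $(1+\gamma)\mathrm{OPT}(W)$.*

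*Proof.* Let $F_0$ be optimal for $W$, and let $F_1$ be optimal for the instance $W'$ of Lemma 5.5. Take the carving of Definition 5.1. We derive $F_1$ along it.

Consider a cluster $U$ and put $K=U\cap T$. By Corollary 5.4, $U$ splits at most $R^2b$ of the $i$-classes of $F_0$ for each $i$. Every $i$-active terminal belongs to one of these classes.

For each split class choose a *delegate*, which is one of its terminals in $U$. For a singleton cluster there is no choice. Otherwise some child of $U$ also splits the class, and we keep that child's delegate.

The ports of $U$ are its delegates and the inner ends of the edges of $F_1$ leaving $U$. A singleton always has its vertex as a port. Thus every port of a cluster is a port of a child. Use the true profiles of $F_1$ for $p$ and $o$.

To form list $i$, order the split $i$-classes by nondecreasing smt. A class $A$ has a tour of length at most $2\,\mathrm{smt}(A)$. So it is covered by at most $2/\delta+1$ balls of radius $\delta\,\mathrm{smt}(A)$ centered in $A$. List these balls class by class, labeled by the delegates.

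Suppose an $i$-active terminal $u\in A'$ is first covered by a ball of $A$. The balls of $A'$ cover $u$, so $\mathrm{smt}(A)\le\mathrm{smt}(A')$. Therefore (5) holds, and $u$ is $i$-connected in $F_1$ to its label. Conditions 3 and 4 follow by transitivity. The cost is $w(F_1)\le(1+\gamma)\mathrm{OPT}(W)$. ∎

This proves Theorem 6.1.

**Proof of Theorem 1.1(c).** Take a rooted binary tree decomposition of width $t$. Make one copy of each vertex for each bag containing it, and join copies in adjacent bags by edges of length zero. Put each original edge in one bag containing its ends, and keep one copy of each terminal as the terminal. The optimum is unchanged.

Carve a subtree by splitting off its child subtrees and then the vertices of its root bag. Each cluster is left by $O(t^2)$ edges of the entire graph. Apply Theorem 6.1 with $\mathcal K$ the terminal sets of these clusters. ∎

## 7 Euclidean Spaces and Planar Graphs

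### 7.1 Networks with Few Ports

The next lemma is a pumping argument. It is related to mimicking networks for bounded connectivity [CDK+21], but we must also control the weight.

**Lemma 7.1.** *Every network with $z$ ports can be replaced by one with the same profile, no greater weight, and at most $f(z)=2^zR(R+1)^{2^{z+R}}$ edges.*

*Proof.* Among networks with this profile and no greater weight, take one with the fewest edges. Deleting any edge changes the profile. So every edge lies in a minimum cut, of value $\lambda\le R$, between some $S\subseteq Z$ and $Z\setminus S$.

Fix $S$, and take $\lambda$ edge-disjoint paths from $S$ to $Z\setminus S$. Each minimum cut consists of exactly one edge from each path. On one path, let $e_1,\dots,e_L$ be, in order, the edges that lie in minimum cuts. It suffices to show $L\le(R+1)^{2^{z+R}}$.

The $S$-sides of minimum cuts are closed under intersection. Let $Y_j$ be the smallest one containing the tail of $e_j$. Then $e_j$ leaves $Y_j$, and $Y_1\subset\dots\subset Y_L$.

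Consider the network induced on $Y_j$ together with its leaving edges, each ending at a new port named after its path. Its profile on $S$ and the new ports takes at most $(R+1)^{2^{z+R}}$ values.

Suppose $j<j'$ give the same profile. Delete $Y_{j'}\setminus Y_j$. On each path, shortcut the segment from its edge leaving $Y_j$ through its edge leaving $Y_{j'}$ to a single edge. The profile on $Z$ is unchanged and the weight does not increase. The number of edges falls, which is a contradiction. ∎

**Proof of Theorem 1.1(b).** We first show that any solution can be reduced to $O(|T|^2)$ edges without increasing its weight. By transitivity, only the fewer than $|T|$ pairs of a maximum spanning forest of the requirements matter. Among feasible networks of no greater weight, take one with the fewest edges. Every edge lies in a minimum cut of value at most $R$ for one of these pairs.

For each pair and each of its paths, form $e_j$ and $Y_j$ as above. At most $|T|$ consecutive differences $Y_{j+1}\setminus Y_j$ contain terminals. A terminal-free set $Y_{j'}\setminus Y_j$ is left by at most $2R$ edges and is incident to $e_j,\dots,e_{j'-1}$. So $j'-j\le f(2R)$ by Lemma 7.1. Thus $L=O(|T|)$, and the bound follows.

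Let $D$ be the largest distance between a pair with positive requirement. Then $D\le\mathrm{OPT}\le R|T|D$, so all vertices of a near-optimal network lie within $2R|T|D$ of a terminal. Moving the Steiner vertices to a grid of spacing $\Theta(\epsilon D/|T|^2)$ adds at most $\epsilon D$ to the weight. Only polynomially many grid points are relevant, and part (a) applies. ∎

### 7.2 A Spanner for Planar Graphs

We contract edges of length zero and use two published results.

**Proposition 7.2 (Mortar Graph** [BKM09]**).** *Given a planar graph, terminals $T$ and $0<\eta<1$, one can find in polynomial time a subgraph $M$ containing $T$ with $w(M)=O(1/\eta)\,\mathrm{smt}(T)$. The part of the graph in each face of $M$, cut open along the face boundary, is a* brick $B$*. Its boundary consists of paths $\mathsf N$ and $\mathsf S$ joined at their ends by two* sides*. With distances measured in $B$:*

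1. *$\mathsf N$ is a shortest path. Each proper subpath of $\mathsf S$ is at most $1+\eta$ times the distance between its ends.*
2. *The vertices of $\mathsf S$, except its last, are covered by at most $\kappa=O(\eta^{-3})$ subpaths $S_i$ with first vertices $s_i$. Each vertex $x$ of $S_i$ is within $\eta\,d(x,\mathsf N)$ of $s_i$ along $\mathsf S$.*
3. *The sides of all bricks have total length $O(\eta)\,\mathrm{smt}(T)$.*

**Proposition 7.3 (Contraction** [Kle08]**).** *For each $p$, the edges of a planar graph can be partitioned in polynomial time into $p$ sets, such that contracting any one of them leaves treewidth $O(p)$.*

**Lemma 7.4 (Spanner).** *In polynomial time one can find a subgraph $H$ of a subdivision of $G$ that has weight at most $C(\gamma,R)\,\mathrm{smt}(T)$ and contains a solution satisfying (1).*

*Proof.* Apply Proposition 7.2 with $\eta=\gamma e^{-1/\gamma}$. Let $F$ be optimal, and let $F_B$ be its edges in the interior of a brick $B$. Regard $B$ as a continuous metric graph, and route network edges along shortest paths in it. Let $\mathsf S'$ be $\mathsf S$ without its last edge and vertex.

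We use random thresholds, as is common for 0-extension problems [CKR05]. Let $\varphi$ be the distance to a vertex or to a path, and let $\ln\theta$ be uniform in an interval of length $L$. The total variation of $\varphi$ along a network $F'$ is at most $w(F')$, and $\theta$ has density $1/(\theta L)$. Hence
$$\mathbf E\big[\theta\cdot\#\{\text{points of }F'\text{ with }\varphi=\theta\}\big]\le w(F')/L.\tag{6}$$

**Part I: Removing the sides.** Consider a side of length $\omega>0$, and let $z$ be its end on $\mathsf N$. Buy a hub joining all boundary vertices within distance $e^{1/\gamma}\omega$ of $z$.

By property 1, such vertices on $\mathsf N$ lie on one subpath of length $O(e^{1/\gamma}\omega)$, and the same holds on $\mathsf S'$. The others lie on the two sides. By property 3, all these hubs together cost $O(\gamma R)\,\mathrm{smt}(T)$.

Choose $\ln(\theta/\omega)$ uniformly in $[0,1/\gamma]$. Cut the edges of $F_B$ at distance $\theta$ from $z$, and move everything of $F_B$ inside this ball to $z$. The hub preserves feasibility. By (6), the expected weight grows by a factor of at most $1+\gamma$.

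After both sides are treated, $F_B$ is attached to the rest of the solution only at vertices of $\mathsf N\cup\mathsf S'$.

**Part II: Projecting onto the boundary.** By property 1, arclength on either of $\mathsf N$ and $\mathsf S'$ is a $(1+\eta)$-Lipschitz real function. Extend it to $B$ with the same constant by McShane's theorem, and clamp it to its original range. This gives maps $\pi_{\mathsf N}$ and $\pi_{\mathsf S}$ from $B$ onto the two paths. Each fixes its path, and stretches distances by at most $1+\eta$ when images are measured along the path.

Put $h_i=d(s_i,\mathsf N)$. Property 2 gives $w(S_i)\le h_i/4$. If $h_i=0$, then $S_i$ is a vertex of $\mathsf N$, and we discard this index.

Let $\alpha_0=e^{-\kappa/\gamma}/4$. For each $i$, place *portals* at spacing at most $\alpha_0h_i$ along two paths. The first is $S_i$. The second is the shortest subpath of $\mathsf N$ containing all its points within $2h_i/\alpha_0$ of $s_i$. There are $O(\kappa/\alpha_0^2)$ portals, and we subdivide edges to make them vertices.

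Choose $\ln\alpha$ uniformly in $[\ln\alpha_0,\ln(1/4)]$, and divide $B$ into three zones.

- A point $v$ is *south* if $d(v,S_i)\le\alpha h_i$ for some $i$.
- Otherwise, it is *free* if $d(v,s_i)<h_i/\alpha$ and $d(v,\mathsf N)>\alpha h_i$ for some $i$.
- Otherwise, it is *north*.

A south point with index $i$ has $d(v,s_i)\le h_i/2$ and $d(v,\mathsf N)\ge h_i/2$. So the south zone borders only the free zone, and all of $\mathsf N$ is north. Every vertex of $\mathsf S'$ is south or lies on $\mathsf N$.

Cut the edges of $F_B$ where the zone changes. Map south pieces by $\pi_{\mathsf S}$, map north pieces by $\pi_{\mathsf N}$, and leave free pieces in place. This fixes all attachment vertices.

At a cut point $v$, one of the following equations holds for some $i$.

- $d(v,S_i)=\theta$, where $\theta=\alpha h_i$.
- $d(v,\mathsf N)=\theta$, where $\theta=\alpha h_i$, and also $d(v,s_i)\le h_i/\alpha$.
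- $d(v,s_i)=\theta$, where $\theta=h_i/\alpha$.

In each case the path onto which the adjacent piece is projected has a portal $y$ with $d(v,y)\le2\theta$. In the third case, take a portal closest to the point of $\mathsf N$ nearest $s_i$.

Join the free end $v$ to $y$, and join $y$ along the path to the image of $v$. The projection fixes $y$, so this costs at most $2\theta+2(1+\eta)\theta\le5\theta$. Edge-disjoint paths have become edge-disjoint walks, so feasibility is preserved.

There are at most $3\kappa$ thresholds, each with $L=\kappa/\gamma$. By (6), the repairs cost $O(\gamma)\,w(F_B)$ in expectation.

To return to vertices of $B$, choose a uniform point on each edge and move the two parts of the edge to their respective ends. Expected lengths do not increase. Now $F_B$ consists of boundary edges and an *inner network* attached only at portals, and its expected weight has grown by a factor $1+O(\gamma)$.

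**Part III: Constructing $H$.** For each brick and each profile on its portals, compute a cheapest network with that profile in the metric of the brick. By Lemma 7.1, exhaustive search takes polynomial time.

Let $H$ consist of $M$, the edges of the hubs from Part I, and each computed network that weighs at most $R$ times the perimeter of its brick. There are constantly many profiles per brick, so $w(H)\le C(\gamma,R)\,\mathrm{smt}(T)$.

Replace each inner network by the computed one with the same profile. If that one was too heavy to keep, use $R$ copies of the brick boundary instead. These are cheaper and have the largest possible profile.

The resulting solution lies in $H$. Its expected weight is at most $(1+O(\gamma))\mathrm{OPT}(W)+O(\gamma R)\,\mathrm{smt}(T)$, so some outcome satisfies (1). The construction of $H$ itself uses no randomness. ∎

**Proof of Theorem 1.1(d).** Apply Proposition 7.3 to $H$ with $p=\lceil C(\gamma,R)/\gamma\rceil$. Buy $R$ copies of the lightest edge set, at cost at most $\gamma R\,\mathrm{smt}(T)$, and contract it. When terminals are identified, keep the largest of the corresponding requirements.

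The optimum does not increase, and the treewidth is now constant, so part (c) applies. The contracted components are hubs, so the solution lifts to $H$. It then lifts to $G$ by taking the least multiplicity along each subdivided edge. This gives (1), and Lemma 2.3 completes the proof. ∎
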